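\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title[Invariant sets of toral endomorphisms]{Dimensions and slices of invariant sets of toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for a totally irreducible Anosov automorphism or expanding endomorphism of a torus, the dimension of every ergodic measure and of every closed invariant set is an explicit function of its entropy. In particular, every such set carries an ergodic measure of full dimension. We also bound the dimension of its intersection with every leaf of an expanding eigenfoliation. Both results follow from a formula for the entropy of an ergodic measure modulo an invariant subspace. Finally, we construct a closed invariant set of a reducible expanding endomorphism of $\T^4$ which has no invariant measure of full dimension.
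\end{abstract}

\subjclass{37C45, 37A35, 28A80}
\keywords{toral endomorphism, Lyapunov dimension, slices, measure of full dimension}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Results for irreducible maps}

We determine the dimensions of all closed invariant sets and ergodic measures of totally irreducible Anosov automorphisms and expanding endomorphisms of tori. We begin with these maps, for which the answer is simplest to state.

Throughout, $A$ is a $d\times d$ integer matrix with non-zero determinant and $T$ is the map it induces on $\T^d=\R^d/\Z^d$. A non-empty closed set $X$ is \emph{invariant} if $TX\subset X$, with equality required when $T$ is invertible. We write $h(X)$ for the topological entropy of $T$ on $X$, and $h(\mu)$ for the entropy of an invariant probability measure $\mu$.

\begin{defi}[Total irreducibility]
The matrix $A$ is \emph{totally irreducible} if the characteristic polynomial of $A^r$ is irreducible over $\Q$ for every $r\geq1$.
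\end{defi}

\begin{defi}[Lyapunov dimension]
Let $\chi_1\leq\dots\leq\chi_u$ be the numbers $\log|\lambda|$, where $\lambda$ runs over the eigenvalues of $A$ with $|\lambda|>1$. Put
\[
D^+(h):=\min_{0\leq j<u}\left(j+\frac{h-\chi_1-\dots-\chi_j}{\chi_{j+1}}\right),
\]
or $D^+:=0$ if $u=0$. Define $D^-$ in the same way from $A^{-1}$, and put $D_A:=D^++D^-$.
\end{defi}

\begin{theo}\label{theo:dimension}
Let $A$ be totally irreducible. Suppose either that all its eigenvalues have modulus greater than $1$, or that $\det A=\pm1$ and none has modulus $1$. Then every ergodic measure $\mu$ and every closed invariant set $X$ satisfy
\[
\dim\mu=D_A(h(\mu)),\qquad \dim_HX=\dim_BX=D_A(h(X)).
\]
In particular, every ergodic measure of maximal entropy on $X$ has dimension $\dim_HX$.
\end{theo}

Here $\dim_H$ and $\dim_B$ are the Hausdorff and box dimensions, and $\dim\mu$ is the almost sure value of the local dimension. No Markov or specification property is required of $X$, and the eigenvalues may be real or complex. The second result is a slicing theorem with no exceptional leaves.

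\begin{theo}\label{theo:slices}
Let $A$ be totally irreducible and let $V\subset\R^d$ be an $A$-invariant subspace on which all eigenvalues have the same modulus $\beta>1$. Then for every closed invariant set $X$ and every $y\in\T^d$, the set $\{v\in V:|v|\leq1,\ y+v\in X\}$ has upper box dimension at most
\[
\max\left\{0,\ \dim V-\frac{h(\T^d)-h(X)}{\log\beta}\right\}.
\]
\end{theo}

The subspace $V$ need not be the most strongly expanded one. A version for arbitrary invariant subspaces is given in Section \ref{section:general}. In Section \ref{section:examples} we show that the last assertion of Theorem \ref{theo:dimension} fails for some reducible maps, in the following strong sense.

\begin{prop}\label{prop:example}
There is an expanding endomorphism of $\T^4$ with a closed invariant set $X$ such that $\dim_HX>2.7$, while every invariant measure on $X$ is supported on a union of two $2$-dimensional subtori.
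\end{prop}

\subsection{Review of earlier work}

For automorphisms of $\T^2$, the formula for $\dim\mu$ is a case of a theorem of Young \cite{Young}. In higher dimensions, upper bounds of the form $D_A$ go back to Douady and Oesterl\'e \cite{DO}. Ledrappier and Young \cite{LY} express the dimension through the entropies along the strong stable and unstable foliations, but their theorem does not evaluate these entropies. The carpets of Bedford \cite{Bedford} and McMullen \cite{McMullen} show that for a diagonal matrix the total entropy does not determine the dimension.

Kenyon and Peres \cite{KP} proved that every closed invariant set carries a measure of full dimension when $T$ is a direct sum of conformal expanding endomorphisms. Gatzouras and Peres \cite{GP} posed the problem for general expanding maps. Das and Simmons \cite{DS} answered it negatively with a self-affine sponge whose maps have different linear parts. As far as we know, the problem has remained open for toral endomorphisms, where the linear part is constant. Theorem \ref{theo:dimension} gives a positive answer for totally irreducible ones, and Proposition \ref{prop:example} gives a negative answer in general.

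The difficulty in the irreducible case is that the invariant subspaces are irrational, so that pieces of an invariant set overlap when projected along them. Hochman \cite{Hochman,HochmanRd} introduced the entropy method for such overlaps, for self-similar measures. Shmerkin \cite{Shmerkin} obtained $L^q$ estimates on the line, which control every fibre of a projection, and Jordan and Rapaport \cite{JR} deduced from them a dimension formula for ergodic measures. These results apply to projections onto a single eigenline. Corso and Shmerkin \cite{CS} extended the $L^q$ theory to homogeneous self-similar measures in $\R^d$. Theorem \ref{theo:slices} can be viewed as an analogue, for one map, of Furstenberg's slicing conjecture, proved by Shmerkin \cite{Shmerkin} and Wu \cite{Wu}.

The closest non-conformal results are those of Rapaport \cite{Rapaport1,Rapaport2} and Z.~Feng \cite{ZFeng} on self-affine sets and Bernoulli measures with diagonal linear parts. They give access to the statement about sets in Theorem \ref{theo:dimension} when $A$ is expanding with real eigenvalues. Here we treat all ergodic measures and all leaves, and we allow rotations to be combined with unequal rates of expansion.

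\subsection{Results for more general maps}\label{section:general}

\begin{defi}[Non-degeneracy]
The matrix $A$ is \emph{non-degenerate} if $A^r$ has $d$ distinct eigenvalues for every $r\geq1$.
\end{defi}

Totally irreducible matrices are non-degenerate. We assume that $A$ is non-degenerate until Section \ref{section:examples}. Then $\R^d$ is a direct sum of real eigenlines and of planes belonging to pairs of complex eigenvalues. Every subspace invariant under a power of $A$ is a sum of some of these. We fix an inner product for which the summands are orthogonal and $A$ acts on each as a similarity.

For a subspace $V$ let $\pi_V$ be the orthogonal projection with \emph{kernel} $V$. If $V$ is $A$-invariant, let $\chi(V)$ be the sum of $\max\{0,\log|\lambda|\}$ over the eigenvalues of $A$ on $V$. Thus $\chi(\R^d)=h(\T^d)$. We identify $\T^d$ with $[0,1)^d$, so that $A^nx$ is a vector in $\R^d$, and we write $\fl{\cdot}$ for the coordinatewise integer part.

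\begin{defi}[Entropy modulo a subspace]\label{defi:projection}
Let $x$ be a random point whose law $\mu$ is ergodic, and let $V$ be $A$-invariant. With $H$ denoting Shannon entropy, put
\[
h(\mu,V):=\lim_{n\to\infty}\frac1nH\big(\fl{\pi_VA^nx}\big).
\]
\end{defi}

The limit is shown to exist in Section \ref{section:entropy}. If $W$ is an $A$-invariant rational subspace, we write $\mu_W$ for the image of $\mu$ on the factor torus $\R^d/(W+\Z^d)$. The next theorem says that these factors account for all loss of entropy under projection.

\begin{theo}\label{theo:main}
Let $A$ be non-degenerate, let $\mu$ be ergodic and let $V$ be $A$-invariant. Then
\[
h(\mu,V)=\min_W\big(h(\mu_W)+\chi(V+W)-\chi(V)\big),
\]
where $W$ runs over the $A$-invariant rational subspaces of $\R^d$. If $A$ is totally irreducible, this reads
\begin{equation}\label{eq:irreducible}
h(\mu,V)=\min\{h(\mu),\ h(\T^d)-\chi(V)\}.
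\end{equation}
\end{theo}

Slices are governed by the entropy which the projection loses.

\begin{defi}
For a closed invariant set $X$ and an $A$-invariant subspace $V$, put
\[
N_n(X,V):=\max_{z\in\Z^d}\#\big\{\fl{A^nx}:x\in X,\ \fl{\pi_VA^nx}=z\big\}.
\]
\end{defi}

\begin{theo}\label{theo:tubes}
If $A$ is non-degenerate, then
\[
\lim_{n\to\infty}\frac1n\log N_n(X,V)=\sup_\mu\big(h(\mu)-h(\mu,V)\big),
\]
where $\mu$ runs over the ergodic measures on $X$. If $A$ is totally irreducible, the limit is $\max\{0,\ h(X)-h(\T^d)+\chi(V)\}$.
\end{theo}

\begin{rema}
Theorem \ref{theo:tubes} shows that the bound in Theorem \ref{theo:slices} is attained by thin neighbourhoods of leaves. We prove no lower bound for a prescribed leaf, and we do not treat degenerate matrices.
\end{rema}

\subsection{Outline of the argument}

The inequality $\leq$ in Theorem \ref{theo:main} is a covering estimate. For the reverse inequality we adapt the scheme of Hochman \cite{Hochman,HochmanRd}, in which growth of entropy under convolution is played against separation of algebraic numbers. The point $x$ has a stationary sequence of integer digits. Long adjacent blocks of digits are nearly independent, so the projection of their combined contribution is nearly a convolution.

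Say that a direction is saturated if dividing by it lowers the entropy by the largest possible amount. Convolution gains nothing in such a direction, so we wish to divide by all of them. If $A$ has complex eigenvalues and $\mu$ is not weakly mixing, a saturated direction might depend on $x$ and rotate along the orbit. We therefore join $\mu$ with the rotation part of $A$ and work in the rotating frame. This is set up in Section \ref{section:entropy}. In that frame we enlarge $V$ to a subspace $U$ modulo which no line is saturated.

In Section \ref{section:growth} we show that, modulo $U$, convolution with any measure of positive entropy increases entropy. The reason is that a sum of many independent samples of such a measure is spread along an eigenline at a positive proportion of scales. We find this by splitting each sample into two-point measures, a device also used by Varj\'u \cite{Varju}.

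In Section \ref{section:deep} we deduce that the projection of a block of digits has negligible entropy below its natural scale. The subspace $U$ need not be algebraic. However, the frame is uniformly distributed, which is enough for the projection to separate blocks that differ modulo a rational subspace $W\subset U$. This is the subspace required in Theorem \ref{theo:main}. The theorems are proved in Section \ref{section:proofs}, and Section \ref{section:examples} contains examples.

\section{Entropy modulo a subspace}\label{section:entropy}

Here we extend Definition \ref{defi:projection} to the rotating frame. The properties needed later are collected in Lemma \ref{lemm:properties}.

\subsection{Entropy at a scale}

The letter $C$ and the notation $O(\cdot)$ refer to constants depending only on $A$, which may change from line to line. Write $A=RB=BR$ with $R$ orthogonal and $B$ positive and self-adjoint. Let $E_0$ be the sum of the eigenspaces of $B$ with eigenvalue at most $1$. Then $B^{-1}$ is a strict contraction of $E_0^\perp$.

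We say that $\xi$ \emph{nearly determines} $\xi'$ if each value of $\xi$ is compatible with at most $C$ values of $\xi'$. In that case $H(\xi'\mid\xi)\leq C$. For example, isometries and bounded perturbations of a random vector $Y$ change $H(\fl Y)$ by $O(1)$.

For a bounded random vector $Y$ in $E_0^\perp$, put
\[
H_n(Y):=H(\fl{B^nY}),\qquad H_{n,l}(Y):=H\big(\fl{B^{n+l}Y}\ \big|\ \fl{B^nY}\big).
\]
We use the same notation for the law of $Y$. The quantity $H_{n,l}$ is concave in the law, and for $l\geq1$
\begin{equation}\label{eq:increment}
0\leq H_{n,l}\leq Cl,\qquad H_{n+l}-H_n=H_{n,l}+O(1).
\end{equation}
Summing the last relation gives, for $M\geq l$,
\begin{equation}\label{eq:average}
H_M\geq\frac1l\sum_{j=0}^{M-l}H_{j,l}-\frac{CM}{l}.
\end{equation}

The inequality of Kaimanovich and Vershik \cite{KV} (see also \cite{Hochman}) states that $H(\nu*\zeta^{*t})-H(\nu)\leq t(H(\nu*\zeta)-H(\nu))$ for finitely supported probability measures on $\Z^d$. Taking integer parts, we obtain for finitely supported probability measures on $E_0^\perp$
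\begin{equation}\label{eq:KV}
H_M(\nu*\zeta^{*t})-H_M(\nu)\leq t\big(H_M(\nu*\zeta)-H_M(\nu)\big)+Ct.
\end{equation}

\begin{lemm}\label{lemm:katok}
Let $x$ have ergodic law $\mu$ and let $W$ be rational and $A$-invariant. Then
\[
H(\fl{A^nx})=nh(\mu)+o(n),\qquad H(\fl{\pi_WA^nx})=nh(\mu_W)+o(n).
\]
On a closed invariant set $X$, the map $x\mapsto\fl{A^nx}$ takes $e^{nh(X)+o(n)}$ values.
\end{lemm}

\begin{proof}
Let $P_n=\{v:|A^jv|\leq1\text{ for }0\leq j\leq n\}$. On each eigenline or plane, $|A^jv|$ is monotone in $j$. Hence each level set of $\fl{A^nx}$ lies in a translate of $CP_n$. It is therefore covered by a number of Bowen $(n,\varepsilon)$-balls bounded in terms of $A$ and $\varepsilon$. Conversely, for small $\varepsilon$ a Bowen ball is the image of a translate of $\varepsilon P_n$, and so meets $O(1)$ level sets. This proves the last assertion.

By Katok's formula \cite{Katok}, for each $\delta\in(0,1)$ the least number of Bowen $(n,\varepsilon)$-balls covering measure $\delta$ has upper and lower exponential growth rates tending to $h(\mu)$ as $\varepsilon\to0$. So the least number of level sets covering measure $\delta$ is $e^{nh(\mu)+o(n)}$. As there are $e^{O(n)}$ level sets in all, the first assertion follows.

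For the second, apply this argument to the factor torus. The image of $x$ in $\R^d/W$ differs from a standard lift of its image in that torus by one of $O(1)$ lattice vectors, which changes the entropy by $O(1)$.
\end{proof}

\subsection{The rotating frame}

Fix an ergodic measure $\mu$. Let $K$ be the closure of the group generated by $R$, a compact abelian Lie group, and let $m_K$ be its Haar measure. Take an ergodic component of $\mu\times m_K$ under $(x,g)\mapsto(Tx,Rg)$ whose marginals are $\mu$ and $m_K$, and pass to its natural extension. This gives a stationary ergodic sequence $(x_n,g_n)_{n\in\Z}$ with $x_{n+1}=Tx_n$ and $g_{n+1}=Rg_n$. We denote the shift by $\sigma$.

\begin{defi}[Digits and blocks]
The \emph{digits} are $a_n:=Ax_{n-1}-x_n$. They lie in a fixed finite subset of $\Z^d$. For $m\leq n$ put
\[
b_{m,n}:=\sum_{m<j\leq n}A^{n-j}a_j=A^{n-m}x_m-x_n,\qquad S_{m,n}:=g_0^{-1}\sum_{m<j\leq n}A^{-j}a_j.
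\]
Write $a_1^n=(a_1,\dots,a_n)$, and let $\cF_n$ be the $\sigma$-algebra generated by $g_0$ and all $a_j$ with $j\leq n$.
\end{defi}

These definitions give
\[
b_{0,n}=\fl{A^nx_0},\qquad B^nS_{m,n}=g_n^{-1}b_{m,n},\qquad S_{0,l}\circ\sigma^j=B^jS_{j,j+l}.
\]
The variable $g_0$ generates a factor of zero entropy. By Pinsker's formula, $H(a_1\mid\cF_0)$ is therefore the entropy rate of the digits. Since $H(a_1^n\mid\cF_0)=nH(a_1\mid\cF_0)$, the mutual information satisfies
\begin{equation}\label{eq:weak}
I(a_1^n;\cF_0)=o(n).
\end{equation}

\begin{defi}[Admissible subspace]
A subspace $U$ is \emph{admissible} if it is $B$-invariant and contains $E_0$. For any $B$-invariant $U$, let $\chi(U)$ be the sum of $\max\{0,\log\lambda\}$ over the eigenvalues $\lambda$ of $B$ on $U$. For admissible $U$, let $\phi_n(U)$ be the value of $H_n$ at the conditional law of $\pi_US_{0,n}$ given $\cF_0$.
\end{defi}

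Thus $\phi_n(U)$ is an $\cF_0$-measurable random variable with values in $[0,Cn]$. The admissible subspaces form a compact set on which $\chi$ is locally constant. For admissible $U$, the projection $\pi_U$ commutes with $B$ and has its image in $E_0^\perp$, so
\begin{equation}\label{eq:tail}
|B^m\pi_US_{m,n}|\leq C\qquad(m\leq n).
\end{equation}

\begin{lemm}\label{lemm:properties}
For admissible $U$ the limit $h(U):=\lim\frac1n\E\phi_n(U)$ exists, and it has the following properties.
\begin{enumerate}
\item $H_n(\pi_US_{0,n}\mid g_0)=nh(U)+o(n)$.
\item If $V$ is $A$-invariant, then $h(\mu,V)$ exists and equals $h(V+E_0)$.
\item If $U\subset U'$ are admissible, then $h(U)\leq h(U')+\chi(U')-\chi(U)$.
\item The function $U\mapsto h(U)$ is lower semicontinuous.
\item Let $\mathcal U$ be a compact set of admissible subspaces, and let $\psi$ be a continuous function on it with $\psi<h$. Then, with probability tending to $1$ as $n\to\infty$, we have $\phi_n(U)\geq n\psi(U)$ for all $U\in\mathcal U$.
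\item $\phi_n(U)/n\to h(U)$ in probability.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\xi_n=\fl{B^n\pi_US_{0,n}}$. By \eqref{eq:tail}, $\xi_{n+p}$ nearly determines $\xi_n$. Also $S_{0,n}$ is $\cF_n$-measurable. The chain rule, applied conditionally on $\cF_0$, gives
\begin{equation}\label{eq:super}
\phi_{n+p}(U)\geq\phi_n(U)+\E[\phi_p(U)\circ\sigma^n\mid\cF_0]-C.
\end{equation}
By Fekete's lemma the limit exists, and $h(U)\geq(\E\phi_p(U)-C)/p$ for every $p$.

Part (1) follows from \eqref{eq:weak}. For (2), the component of $A^nx_0$ in $E_0$ is bounded, so we may assume $V\supset E_0$. Then $B^n\pi_VS_{0,n}=g_n^{-1}\pi_Vb_{0,n}$, and (2) follows from (1) and \eqref{eq:weak}. For (3), the component of $B^nS_{0,n}$ in $U'\cap U^\perp$ ranges over a set meeting at most $Ce^{n(\chi(U')-\chi(U))}$ unit cubes.

For fixed $p$ and $U_0$, the vector $B^pS_{0,p}$ is bounded. Hence $\phi_p(U)\geq\phi_p(U_0)-C$ for all $U$ in a neighbourhood of $U_0$ which depends on $p$. This proves (4). Now iterate \eqref{eq:super}, starting from each of $0,\dots,p-1$, and average. For all $U$ in the neighbourhood we get
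\[
\phi_n(U)\geq\frac1p\sum_{j=0}^{n-p}\E[\phi_p(U_0)\circ\sigma^j-C\mid\cF_0]-C.
\]
By the ergodic theorem the right hand side, divided by $n$, converges in $L^1$ to $(\E\phi_p(U_0)-C)/p$. For large $p$ this exceeds $\psi(U_0)$. Shrinking the neighbourhood and taking a finite cover of $\mathcal U$ proves (5).

Finally, $\phi_n(U)/n$ is bounded and its mean tends to $h(U)$. By (5) it is at least $h(U)-o(1)$ in probability. This gives (6).
\end{proof}

\section{Growth of entropy under convolution}\label{section:growth}

This section is devoted to Proposition \ref{prop:growth}. Fix an admissible $U\neq\R^d$. By an \emph{eigenline} we now mean a $B$-invariant line $L\subset U^\perp$. Let $\nu_M$ be the conditional law of $\pi_US_{0,M}$ given $\cF_0$, so that $H_M(\nu_M)=\phi_M(U)$.

\begin{defi}
The subspace $U$ is \emph{unsaturated} if $h(U)<h(U+L)+\chi(L)$ for every eigenline $L$. A \emph{local measure} is a finitely supported probability measure on $U^\perp$ whose support lies in a translate of $[0,1)^d$.
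\end{defi}

\begin{prop}\label{prop:growth}
Let $U$ be unsaturated and let $c>0$. There is $\delta>0$ such that the following holds with probability tending to $1$ as $M\to\infty$. Every local measure $\zeta$ with $H_M(\zeta)\geq cM$ satisfies
\[
H_M(\nu_M*\zeta)\geq H_M(\nu_M)+\delta M.
\]
\end{prop}

We first find measures spread along eigenlines inside a convolution power of $\zeta$, and then measure the entropy which they add.

\subsection{Finding segments}

\begin{defi}[Segment]
Let $L$ be an eigenline. A \emph{$(j,l,L)$-segment} is a translate of the law of $B^{-j}P$, where $P$ is a random vector in $U^\perp$ with
\[
|P|\leq C_0,\qquad\operatorname{dist}(B^lP,L)\leq C_0,\qquad H_l(P)\geq l\chi(L)-C_0.
\]
Here $C_0$ is a constant depending only on $A$, large enough for the next proof.
\end{defi}

\begin{lemm}\label{lemm:segments}
For each $c>0$ there is $c'>0$ with the following property. For every $l\geq1$ there is $t\geq1$ such that, if $M$ is sufficiently large and $\zeta$ is a local measure with $H_M(\zeta)\geq cM$, then at least $c'M$ integers $j\in[0,M-l]$ are good. Here $j$ is \emph{good} if, for some eigenline $L$, the measure $\zeta^{*t}$ is a convex combination of probability measures in which $(j,l,L)$-segments have total weight $\frac12$.
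\end{lemm}

\begin{proof}
\emph{Step 1: scales at which $\zeta$ branches.} Let $Z$ have law $\zeta$. For $0\leq k<M$, let $Z'$ be a conditionally independent copy of $Z$ given $\fl{B^kZ}$, and put $v=B^k(Z-Z')$. Then $|v|\leq C$.

Fix $p\geq1$. Given $Z'$, the variable $\fl{B^{k+p}Z}$ has at most $e^{Cp}$ values, and it has $O(1)$ values on the event $|v|\leq\|B\|^{-p}$. Therefore
\[
H_{k,p}(Z)=H\big(\fl{B^{k+p}Z}\mid Z'\big)\leq C+Cp\,\Prob\big[|v|>\|B\|^{-p}\big].
\]
By \eqref{eq:increment}, the sum of the left hand side over $k$ is at least $cpM-CM-Cp^2$. Choose $p$ large in terms of $c$. We obtain $c_1\in(0,1)$, depending only on $c$ and $A$, such that for large $M$ at least $c_1M$ values of $k$ satisfy $\Prob[|v|\geq c_1]\geq c_1$. Call these values \emph{active}.

\emph{Step 2: a binomial sum.} Call $w\in U^\perp\setminus\{0\}$ \emph{aligned} if its component $w'$ in some eigenspace of $B$ satisfies $|w-w'|\leq\|B\|^{-l}|w|$. The ratio of the lengths of two non-zero components of $B^{-s}w$ is a non-constant geometric progression in $s$. Hence there is an integer $C_1$, depending only on $A$, such that for every $w\neq0$ the vector $B^{-s}w$ is aligned for all but $C_1l$ integers $s$. Put
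\[
s_0=2(C_1+1)l,\qquad q_0=\lceil\|B\|^{s_0}/c_1\rceil,\qquad t_0=100q_0^2.
\]

Let $k$ be active. By the pigeonhole principle there is $v_k\in U^\perp$ with $c_1\leq|v_k|\leq C$ and $\Prob[|v-v_k|\leq1/t_0]\geq c_2$, where $c_2>0$ depends only on $A$, $c$ and $l$. Take $t$ independent copies $(Z_i,Z_i')$ of $(Z,Z')$. We choose $t$, in terms of $t_0$ and $c_2$, so that with probability at least $\frac34$ there are $t_0$ indices for which one of $\pm B^k(Z_i-Z_i')$ is within $1/t_0$ of $v_k$.

Condition on all the unordered pairs $\{Z_i,Z_i'\}$, and suppose that this event holds. The $Z_i$ are now independent and uniform on their pairs. Condition also on the values of all the $Z_i$ except those with the first $t_0$ such indices. Then
\begin{equation}\label{eq:binomial}
B^k(Z_1+\dots+Z_t)=z+Nv_k+e,
\end{equation}
where $z$ is constant, $N$ is binomial with parameters $t_0$ and $\frac12$, and $|e|\leq1$.

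\emph{Step 3: segments.} At least $s_0/2$ integers $s\in(l,s_0]$ make $w=B^{-s}v_k$ aligned. Fix one, and let $L$ be the line through the corresponding component $w'$. Put $j=k-s$ and $q=\lceil1/|w|\rceil\leq q_0$.

Divide $\Z$ into intervals of $q$ integers, and on each interval replace the probabilities of $N$ by their minimum. They are unimodal and at most $t_0^{-1/2}$, so this removes mass at most $2qt_0^{-1/2}\leq\frac15$. Thus a part of $\zeta^{*t}$ of mass at least $\frac34\cdot\frac45>\frac12$ is a mixture of translates of laws of variables $B^{-j}P$, where
\[
P=uw+B^{-s}e,\qquad u\text{ is uniform on }\{0,\dots,q-1\},\qquad|e|\leq1.
\]

We check that these are segments. First, $|P|\leq q|w|+1\leq C$. Next, since $s>l$, we have $|B^{l-s}e|\leq1$ and $|B^lw|\leq C$. Alignment gives $q|B^l(w-w')|\leq q|w|\leq C$, so $B^lP$ is within $C$ of $L$. Finally, $B^lP$ lies in a given unit cube with probability at most
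\[
\frac{C}{q|B^lw|}\leq\frac{C|w|}{|B^lw'|}\leq Ce^{-l\chi(L)}.
\]
This gives the entropy bound, so $j$ is good.

There are at least $(c_1M-s_0)s_0/2$ such pairs $(k,s)$ with $k\geq s_0$, and each $j$ arises from at most $s_0$ of them. We may therefore take $c'=c_1/3$, which does not depend on $l$.
\end{proof}

\subsection{The entropy added by a segment}

\begin{lemm}\label{lemm:add}
Let $0\leq j\leq M-l$. Every finitely supported probability measure $\rho$ on $U^\perp$ satisfies
\[
H_{j,l}(\nu_M*\rho)\geq\E[\phi_l(U)\circ\sigma^j\mid\cF_0]-C.
\]
If $\rho$ is a $(j,l,L)$-segment, then
\[
H_{j,l}(\nu_M*\rho)\geq\E[\phi_l(U+L)\circ\sigma^j\mid\cF_0]+l\chi(L)-C.
\]
\end{lemm}

\begin{proof}
We start with the second inequality. By concavity we may replace $\nu_M$ by the conditional law of $\pi_US_{0,M}$ given $\cF_j$, and average afterwards. Then $\pi_US_{0,j}$ is constant, and $Y=B^j\pi_US_{j,j+l}$ has law $\nu_l\circ\sigma^j$. Let $P$ be as in the definition of a segment and independent of $Y$. Both $Y$ and $P$ are bounded, and so is $B^{j+l}\pi_US_{j+l,M}$, by \eqref{eq:tail}. The entropy to be estimated is therefore $H_l(Y+P)+O(1)$.

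Since $B^lP$ stays near $L$, the variable $\fl{B^l(Y+P)}$ nearly determines $\fl{B^l\pi_{U+L}Y}$. Given $Y$, its entropy is $H_l(P)+O(1)$. Hence
\[
H_l(Y+P)\geq H_l(\pi_{U+L}Y)+H_l(P)-C\geq\phi_l(U+L)\circ\sigma^j+l\chi(L)-C.
\]
For the first inequality, concavity reduces us to a point mass $\rho$. The same conditioning then gives $H_l(Y)+O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
The eigenlines form a compact set. By Lemma \ref{lemm:properties}(4) there is $\eta>0$ such that $h(U+L)+\chi(L)>h(U)+2\eta$ for all of them. Let $\Delta_l$ be the least non-negative number such that
\[
\frac{\phi_l(U)}l\geq h(U)-\Delta_l,\qquad
\inf_L\left(\frac{\phi_l(U+L)}l+\chi(L)\right)\geq h(U)+2\eta-\Delta_l.
\]
These random variables are uniformly bounded, and $\E\Delta_l\to0$ by Lemma \ref{lemm:properties}(5) and (6).

Let $c'$ be given by Lemma \ref{lemm:segments}, and for a given $l$ let $t$ be as in that lemma. Concavity and Lemma \ref{lemm:add} show that
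\[
\frac1lH_{j,l}(\nu_M*\zeta^{*t})\geq h(U)+\eta\,\mathbf 1_{\{j\text{ is good}\}}-\E[\Delta_l\circ\sigma^j\mid\cF_0]-\frac Cl.
\]
Inserting this into \eqref{eq:average} gives, uniformly in $\zeta$,
\[
\frac1MH_M(\nu_M*\zeta^{*t})\geq h(U)+c'\eta-\frac1M\sum_{j=0}^{M-l}\E[\Delta_l\circ\sigma^j\mid\cF_0]-\frac Cl-o(1).
\]
Fix $l$ with $\E\Delta_l+C/l<c'\eta/4$. By the ergodic theorem, the average on the right tends to $\E\Delta_l$ in $L^1$. Also $H_M(\nu_M)/M\to h(U)$ in probability. So, with probability tending to $1$, all the measures $\zeta$ in question satisfy
\[
H_M(\nu_M*\zeta^{*t})\geq H_M(\nu_M)+\tfrac12c'\eta M.
\]
By \eqref{eq:KV} the proposition holds with $\delta=c'\eta/(3t)$.
\end{proof}

\section{Blocks at fine scales}\label{section:deep}

We now estimate the entropy of $\pi_US_{-n,0}=\pi_Ug_0^{-1}b_{-n,0}$ at exponentially small scales, from above and from below. The two estimates are as follows.

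\begin{prop}\label{prop:upper}
If $U$ is unsaturated, then for every integer $r\geq1$
\[
H_{rn}(\pi_US_{-n,0}\mid g_0)\leq nh(U)+o(n).
\]
\end{prop}

\begin{prop}\label{prop:lower}
For every admissible $U\neq\R^d$ there are an $A$-invariant rational subspace $W\subset U$ and an integer $r\geq1$ such that
\[
H_{rn}(\pi_US_{-n,0}\mid g_0)\geq nh(\mu_W)-o(n).
\]
\end{prop}

\subsection{The upper bound}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Put $m=rn$, $Z=\pi_US_{-n,0}$ and $Y=Z+\pi_US_{0,m}=\pi_US_{-n,m}$. By stationarity, Lemma \ref{lemm:properties}(1) and \eqref{eq:tail},
\begin{equation}\label{eq:budget}
\begin{aligned}
H_0(Z\mid g_0)&=nh(U)+o(n),\\
H_m(Y\mid g_0)-H_0(Y\mid g_0)&=mh(U)+o(n).
\end{aligned}
\end{equation}
Fix $c>0$, let $\delta$ be given by Proposition \ref{prop:growth}, and fix a large $M$. Below, $k$ runs over the multiples of $M$ in $[0,m-M]$. Let $\cG_k\subset\cF_k$ be generated by $g_0$, $a_1^k$ and the variables $\fl{B^iZ}$ for $i=0,M,\dots,k$. Let $\zeta_k$ be the conditional law of $B^kZ$ given $\cG_k$. It is a local measure.

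The variables generating $\cG_k$ determine $S_{0,k}$ and nearly determine $\fl{B^kY}$. Together with \eqref{eq:increment} and \eqref{eq:tail}, this gives
\begin{equation}\label{eq:window}
H_{k+M}(Y\mid g_0)-H_k(Y\mid g_0)\geq H_{k+M}(Z+\pi_US_{k,k+M}\mid\cG_k)-C.
\end{equation}

We claim that the entropy on the right differs from $\E H_M((\nu_M\circ\sigma^k)*\zeta_k)$ by an amount tending to $0$ as $k\to\infty$, uniformly in $n$. Let $p_k$ be the law of $(a_{k+1},\dots,a_{k+M})$ given $\cF_k$, and let $p_k'$ be its law given $(g_0,a_1^k)$. By stationarity and martingale convergence, $\E\|p_k-p_k'\|_1\to0$.

As $Z$ is $\cF_k$-measurable, the joint law of $B^kZ$ and these digits given $\cG_k$ is $\E[\delta_{B^kZ}\times p_k\mid\cG_k]$. As $p_k'$ is $\cG_k$-measurable, replacing $p_k$ by $p_k'$ here yields $\zeta_k\times p_k'$. The joint law is therefore at expected distance at most $2\E\|p_k-p_k'\|_1$ from $\zeta_k\times p_k$. Given $\cG_k$, the variable whose entropy is being taken has at most $e^{CM}$ values. The claim follows from the uniform continuity of entropy on a finite simplex.

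We always have $H_M(\nu*\zeta)\geq H_M(\nu)-C$. Let $\varepsilon_M$ be the probability that the conclusion of Proposition \ref{prop:growth} fails. That conclusion concerns all $\zeta$ simultaneously, so
\[
\E H_M((\nu_M\circ\sigma^k)*\zeta_k)\geq\E\phi_M(U)-C+\delta M\big(\Prob[H_M(\zeta_k)\geq cM]-\varepsilon_M\big).
\]
Sum \eqref{eq:window} over $k$ and compare with \eqref{eq:budget}. This gives
\[
\limsup_{n\to\infty}\frac Mm\sum_k\Prob[H_M(\zeta_k)\geq cM]\leq\varepsilon_M+\frac{Mh(U)-\E\phi_M(U)+C}{\delta M}.
\]
We choose $M$ so that the right hand side is less than $c$. Since $H_M(\zeta_k)\leq CM$, it follows that $\sum_k\E H_M(\zeta_k)\leq Ccm$ for large $n$.

On the other hand, the chain rule gives
\begin{align*}
\sum_k\E H_M(\zeta_k)&=\sum_kH\big(\fl{B^{k+M}Z}\mid\cG_k\big)\\
&\geq H_m\big(Z\mid g_0,a_1^m,\fl Z\big)-CM.
\end{align*}
Since $Z$ and $g_0$ are $\cF_0$-measurable, \eqref{eq:weak} shows that removing $a_1^m$ from the conditioning changes the last entropy by $o(n)$. With \eqref{eq:budget} we get
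\[
H_m(Z\mid g_0)\leq nh(U)+Ccrn+o(n).
\]
As $c$ was arbitrary, the proof is complete.
\end{proof}

\subsection{The lower bound}

In this subsection constants may also depend on $U$.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $K^0$ be the identity component of $K$ and put $U^0=\bigcap_{g\in K^0}gU$. This subspace is invariant under $B$ and $K^0$, hence under a power of $A$. By non-degeneracy it is a sum of eigenlines and planes of $A$. It is therefore invariant under $A$ and $K$, and it is defined by linear equations with algebraic coefficients.

Let $W$ be the span of $U^0\cap\Z^d$. It is rational, $A$-invariant and contained in $U$. If $z\in\Z^d\setminus W$, one of the defining linear forms does not vanish at $z$. Taking the norm of its value gives Liouville's inequality
\begin{equation}\label{eq:liouville}
|\pi_{U^0}z|\geq(C|z|)^{-C}.
\end{equation}

For a unit vector $y\perp U^0$ consider $f_y(g)=|\pi_Ug^{-1}y|^2$. On each component of $K$ this is a trigonometric polynomial of bounded degree. If it vanished on $g_1K^0$, then $g_1^{-1}y$, and hence $y$, would lie in $U^0$. By compactness its supremum on each component is thus bounded below, uniformly in $y$. The Remez inequality states that a trigonometric polynomial of bounded degree on a torus is smaller than $\varepsilon$ times its supremum on a set of measure at most $C\varepsilon^{1/C}$. Hence
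\begin{equation}\label{eq:remez}
m_K\{g:|\pi_Ug^{-1}y|\leq\varepsilon\}\leq C\varepsilon^{1/C}.
\end{equation}

The possible differences $z$ of two values of $b_{-n,0}$ are integer vectors of length $e^{O(n)}$, and there are $e^{O(n)}$ of them. Also $\pi_Ug^{-1}z=\pi_Ug^{-1}\pi_{U^0}z$ for $g\in K$. By \eqref{eq:liouville}, \eqref{eq:remez} and a union bound, there is $C_2$ such that, with probability tending to $1$,
\[
|\pi_Ug_0^{-1}z|\geq e^{-C_2n}\qquad\text{for all such }z\notin W.
\]
Since $B$ expands $U^\perp$, we can choose $r$ so that, for these $g_0$, the variable $\fl{B^{rn}\pi_Ug_0^{-1}b_{-n,0}}$ determines $\pi_Wb_{-n,0}$. The latter has $e^{O(n)}$ values, so
\[
H_{rn}(\pi_US_{-n,0}\mid g_0)\geq H(\pi_Wb_{-n,0}\mid g_0)-o(n).
\]
By stationarity, \eqref{eq:weak} and Lemma \ref{lemm:katok}, the right hand side is at least $nh(\mu_W)-o(n)$.
\end{proof}

\section{Proofs of the main theorems}\label{section:proofs}

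We prove the entropy formula first, and then derive the results on slices and on dimension from it.

\subsection{The entropy formula}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Replacing $V$ by $V+E_0$ changes neither side, so we may assume that $V$ is admissible. If $W$ is rational and $A$-invariant, then $\fl{\pi_WA^nx}$ nearly determines $\fl{\pi_{V+W}A^nx}$. Thus $h(V+W)\leq h(\mu_W)$ by Lemmas \ref{lemm:katok} and \ref{lemm:properties}(2). The inequality $\leq$ now follows from Lemma \ref{lemm:properties}(3).

For the converse, take an admissible $U\supset V$ of largest dimension such that
\[
h(V)=h(U)+\chi(U)-\chi(V).
\]
If $U=\R^d$, then equality holds in the theorem with $W=\R^d$. Otherwise $U$ is unsaturated, by its maximality and Lemma \ref{lemm:properties}(3). Propositions \ref{prop:upper} and \ref{prop:lower} then give an $A$-invariant rational $W\subset U$ with $h(\mu_W)\leq h(U)$. Since $V+W\subset U$,
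\[
h(\mu,V)=h(V)\geq h(\mu_W)+\chi(V+W)-\chi(V).
\]
If $A$ is totally irreducible, the only choices for $W$ are $0$ and $\R^d$, which gives \eqref{eq:irreducible}.
\end{proof}

\subsection{Slices}

The next argument follows Misiurewicz's proof of the variational principle \cite{Misiurewicz}.

\begin{proof}[Proof of Theorem \ref{theo:tubes}]
Replacing $V$ by $V+E_0$ changes $N_n=N_n(X,V)$ by a bounded factor, so assume $V\supset E_0$. Let $\kappa$ be the supremum in the theorem. For a random point $x$ of $X$ we have $H(\fl{A^nx})\leq H(\fl{\pi_VA^nx})+\log N_n$. Hence $\liminf\frac1n\log N_n\geq\kappa$.

For the upper bound, regard $a_j$ and $b_{j,n}$ as functions of $x=x_0$. For any probability measure $\rho$ on $\T^d$ put
\[
\Psi_l(\rho):=H\big(b_{0,l}\mid\fl{\pi_Vb_{0,l}}\big)=H(b_{0,l})-H(\fl{\pi_Vb_{0,l}}),
\]
where $x$ has law $\rho$. This is concave in $\rho$. Let $\rho_n$ be uniform on $N_n$ points of $X$ with distinct values of $b_{0,n}$ and a common value $z$ of $\fl{\pi_VA^nx}$. For these points and $j+l\leq n$,
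\[
\pi_Vb_{j,j+l}=A^{j+l-n}\pi_Vz-A^l\pi_Vb_{0,j}+O(1).
\]
So $b_{0,j}$ nearly determines $\fl{\pi_Vb_{j,j+l}}$. With entropies taken under $\rho_n$, it follows that
\[
H(b_{0,j+l})-H(b_{0,j})\leq H(b_{j,j+l}\mid b_{0,j})\leq\Psi_l(T^j\rho_n)+C.
\]
Put $\bar\rho_n=\frac1n\sum_{j=0}^{n-1}T^j\rho_n$. Summing over $j$ and using concavity gives
\begin{equation}\label{eq:variational}
\log N_n=H(b_{0,n})\leq\frac nl\big(\Psi_l(\bar\rho_n)+C\big)+Cl.
\end{equation}

Pass to a subsequence which realises $\limsup\frac1n\log N_n$ and along which $\bar\rho_n$ converges. The limit $\rho$ is an invariant measure on $X$. We can couple $\bar\rho_n$ with $\rho$ so that the representatives in $[0,1)^d$ differ by a bounded integer vector plus an error tending to $0$ in probability. For fixed $l$, each of the two entropies in $\Psi_l$ then changes by at most $C+o(1)$. So \eqref{eq:variational} gives
\[
\limsup_{n\to\infty}\frac1n\log N_n\leq\frac{\Psi_l(\rho)+C}{l}.
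\]

Let $\rho=\int\mu\,d\tau(\mu)$ be the ergodic decomposition. The entropy rate of the digits under $\rho$ is the integral of their rates under the components. So the mutual information between $a_1^l$ and the component is $o(l)$, and
\[
\Psi_l(\rho)\leq\int\Psi_l(\mu)\,d\tau(\mu)+o(l).
\]
For ergodic $\mu$ on $X$ we have $\Psi_l(\mu)/l\to h(\mu)-h(\mu,V)\leq\kappa$. Letting $l\to\infty$ and using bounded convergence proves the first assertion. The second follows from \eqref{eq:irreducible} and the variational principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:slices}]
The representative of $y+v$ in $[0,1)^d$ is $x=y+v-z$, where $z$ is one of $O(1)$ integer vectors. For fixed $z$, the vector $\pi_VA^nx$ does not depend on $v$. Hence the image under $A^n$ of the set in the theorem meets $O(N_n(X,V))$ unit cubes. The set itself is therefore covered by $O(N_n(X,V))$ balls of radius $\beta^{-n}$. Apply Theorem \ref{theo:tubes}, noting that $\chi(V)=\dim V\log\beta$.
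\end{proof}

\subsection{Dimension}

\begin{proof}[Proof of Theorem \ref{theo:dimension}]
Let $\pi^+=\pi_{E_0}$ and $\pi^-=I-\pi^+$. Given $k>0$, put $n_i=\fl{k/\chi_i}$ for $1\leq i\leq u$, and $n_{u+1}=0$.

We begin with upper bounds. Let $0\leq j<u$ and $n=n_{j+1}$. The image under $\pi^+$ of a level set of $\fl{A^nx}$ lies in a box with sides $Ce^{-n\chi_i}$. It is thus covered by $C\exp(jk-n(\chi_1+\dots+\chi_j))$ balls of radius $e^{-k}$. By Lemma \ref{lemm:katok},
\begin{equation}\label{eq:cover}
\overline{\dim}_B\,\pi^+X\leq D^+(h(X)),\qquad H(\fl{e^k\pi^+x})\leq kD^+(h(\mu))+o(k).
\end{equation}

For the lower bound, let $V_i$ be the sum of $E_0$ and the eigenspaces of $B$ with eigenvalue greater than $e^{\chi_i}$. Put $\xi_i=\fl{\pi_{V_i}b_{0,n_i}}$. The variable $\fl{e^k\pi^+x_0}$ nearly determines each $\xi_i$, and $\xi_{i+1},\dots,\xi_u$ are $\cF_{n_{i+1}}$-measurable. The chain rule and Lemma \ref{lemm:properties} give
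\begin{align*}
H(\fl{e^k\pi^+x_0}\mid\cF_0)&\geq\sum_{i=1}^uH(\xi_i\mid\cF_{n_{i+1}})-C\\
&=\sum_{i=1}^u(n_i-n_{i+1})h(\mu,V_i)-o(k).
\end{align*}
Put $h_i=\min\{h(\mu),\chi_1+\dots+\chi_i\}$ and $h_0=0$. By \eqref{eq:irreducible}, $h(\mu,V_i)=h_i$ whenever $n_i\neq n_{i+1}$. Summation by parts now gives
\begin{equation}\label{eq:unstable}
H(\fl{e^k\pi^+x_0}\mid\cF_0)\geq k\sum_{i=1}^u\frac{h_i-h_{i-1}}{\chi_i}-o(k)=kD^+(h(\mu))-o(k).
\end{equation}

If $A$ is expanding, then $\pi^+$ is the identity. If $\det A=\pm1$, we apply \eqref{eq:cover} and \eqref{eq:unstable} to $A^{-1}$ as well. This gives $\overline{\dim}_B\,\pi^-X\leq D^-(h(X))$ and $H(\fl{e^k\pi^-x_0})=kD^-(h(\mu))+o(k)$. Moreover $\pi^-x_0=-\lim_{n\to\infty}\pi^-b_{-n,0}$ is $\cF_0$-measurable, so \eqref{eq:unstable} shows that the two entropies add up to within $o(k)$. In both cases we conclude that
\[
H(\fl{e^kx_0})=kD_A(h(\mu))+o(k),\qquad\overline{\dim}_BX\leq D_A(h(X)).
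\]

The measure $\mu$ is exact dimensional. For automorphisms this holds because every hyperbolic ergodic measure of a $C^{1+\alpha}$ diffeomorphism is exact dimensional \cite{BPS}. In the expanding case $x_0=\sum_{j\geq1}A^{-j}a_j$, and it holds because the image of an ergodic measure under the coding map of a contracting affine system is exact dimensional \cite{Feng}. The dimension of such a measure equals its entropy dimension \cite{Young}, so $\dim\mu=D_A(h(\mu))$.

Finally, $T$ is expansive, or positively expansive, so $X$ carries an ergodic measure of entropy $h(X)$. Hence $\dim_HX\geq D_A(h(X))$, which completes the proof.
\end{proof}

\section{Examples}\label{section:examples}

\subsection{An automorphism with complex eigenvalues}

Let $A$ be the companion matrix of $t^4-t-1$. Its eigenvalues are $\beta\approx1.221$, a conjugate pair of modulus $\alpha\approx1.063$, and a real number near $-0.724$. The Galois group is $S_4$, so $\Q(\beta)$ has no proper subfield other than $\Q$. As $\beta>1$ is a unit, none of its positive powers is rational. Hence $A$ is totally irreducible.

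The entropy of $T$ is $h_0=2\log\alpha+\log\beta$. By Theorem \ref{theo:dimension}, a closed invariant set of entropy $h$ has dimension
\[
\frac h{h_0}+\min\left\{\frac h{\log\alpha},\ 2+\frac{h-2\log\alpha}{\log\beta}\right\}.
\]
By Theorem \ref{theo:slices}, it meets every strong unstable line in a set of Hausdorff dimension zero if $h\leq2\log\alpha$. It meets every weak unstable plane in a set of Hausdorff dimension zero if $h\leq\log\beta$.

\subsection{A set with no measure of full dimension}

The function $D^+$ is concave. The following construction exploits this by sharing entropy between two factors, in a way that no ergodic measure on the set can reproduce.

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $A_0=\left(\begin{smallmatrix}3&1\\1&2\end{smallmatrix}\right)$ and $A=A_0\oplus A_0$. The eigenvalues of $A_0$ are $\beta_1=(5-\sqrt5)/2$ and $\beta_2=(5+\sqrt5)/2$, with product $5$. Use coordinates along the corresponding eigenlines. The product of the two coordinates of a non-zero integer vector is bounded away from zero, since it is a fixed multiple of an integral quadratic form with no non-trivial rational zero. So a rectangle of area $S$ with sides parallel to the eigenlines contains $O(1+S)$ integer points.

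Let $d_1,d_2,\dots$ be independent and uniform on a complete set of residues of $\Z^2$ modulo $A_0\Z^2$ containing $0$. Put $I_j=(j^2,(j+1)^2]\cap\Z$ for $j\geq0$, and
\[
y=\sum_{j\text{ even}}\ \sum_{n\in I_j}A_0^{-n}d_n,\qquad y'=\sum_{j\text{ odd}}\ \sum_{n\in I_j}A_0^{-n}d_n.
\]
Let $X$ be the closure in $\T^4$ of the forward orbit of the support of the law of $(y,y')$.

We estimate the probability that $y$ lies in a given ball of radius $e^{-k}$. Put $n_i=\fl{k/\log\beta_i}$. Applying $A_0^{n_2}$, we see that the ball leaves $O(1)$ possibilities for the digits of $y$ up to time $n_2$. Their total probability is at most $5^{-n_2/2}e^{O(\sqrt k)}$.

Next let $I_j=(p,p+l]\cap\Z$, with $j$ even, $p\geq n_2$ and $p+2l\leq n_1$. The vector $z=\sum_{n\in I_j}A_0^{p+l-n}d_n$ is uniform on $5^l$ integer points, and its second coordinate is $O(\beta_2^l)$. The sum $y$ has no terms with $p+l<n\leq p+2l$. So, given the earlier digits, the ball confines the first coordinate of $z$ to an interval of length $O(\beta_1^{-l})$. This has probability $O(\beta_2^l\beta_1^{-l}5^{-l})=O(\beta_1^{-2l})$.

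There are $O(\sqrt k)$ such intervals $I_j$, of total length $(n_1-n_2)/2+O(\sqrt k)$. The probability of the ball is therefore at most
\[
5^{-n_2/2}\beta_1^{n_2-n_1}e^{O(\sqrt k)}=e^{-sk+O(\sqrt k)},\qquad s=\frac32-\frac{\log\beta_1}{2\log\beta_2}>1.37.
\]
The same holds for $y'$, which is independent of $y$. The mass distribution principle gives $\dim_HX\geq2s>2.7$.

It remains to locate the invariant measures. Let $F=(\T^2\times\{0\})\cup(\{0\}\times\T^2)$. If $n+1,\dots,n+m$ lie in the same $I_j$, then $T^n(y,y')$ is within $O(\beta_1^{-m})$ of $F$. For fixed $m$, this condition fails for only $O(m\sqrt N)$ of any $N$ consecutive values of $n$.

So, for each $\varepsilon>0$, these orbits visit the set $\{x:\operatorname{dist}(x,F)>\varepsilon\}$ at most $o(N)$ times in any $N$ consecutive steps, uniformly. This set is open, so the same bound holds for every orbit in $X$. Every invariant measure on $X$ thus gives it mass zero, and is supported on $F$.
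\end{proof}

\end{document}
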